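\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{Sign and Size of Resonances of Arbitrary Order\\ in 2-D Symplectic Map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\maketitle

\begin{abstract}
Resonances of arbitrary order are studied near an elliptic fixed point of a two-dimensional symplectic map. If a single constant attached to the nonlinearity is non-zero, every resonance $p/q$ in a fixed interval $(0,\alpha_0)$ produces exactly one chain of $q$ islands. The resonant coefficient, which fixes the position and the width of the islands, obeys a universal asymptotic formula, uniformly in $p$ and $q$. Its growth rate is given by the Brjuno function. For irrational rotation numbers in the same interval, the complex invariant curve through the fixed point converges exactly at the Brjuno numbers. The constant is proved to be positive for the H\'enon map.

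Keywords: symplectic mappings, renormalization, H\'enon map, resonant islands, Brjuno function
\end{abstract}

\section{Introduction}

The renormalization group (RG) method \cite{CGO} replaces a secular perturbation series by an equation for a slowly varying amplitude. After it had been adapted to symplectic maps \cite{GN,TD}, Maruo, Goto and Nozaki \cite{MGN} used it to find the resonance structure near an elliptic fixed point for the frequencies $2\pi/q$, $q=3,4,5$. They expected a chain of $q$ islands for $q\ge6$ as well. By a theorem of Meyer \cite{Meyer}, such a chain is born at the frequency $\om=2\pi p/q$, $q\geq 5$, if the twist and a resonant coefficient $C_{p/q}$ are non-zero. This is a new condition for each resonance. The coefficient appears at order $q-1$ of perturbation theory, as a sum of terms of both signs which contain small divisors. It can be computed order by order \cite{BGSTT,SV}, but we know of no earlier work giving its sign or size uniformly in $p$ and $q$.

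Sharp estimates in the presence of small divisors are known for some other maps. Yoccoz \cite{Yoccoz} and Buff and Ch\'eritat \cite{BC} treated the quadratic polynomial by methods of one complex variable. Davie \cite{Davie} treated the semi-standard map \cite{GP}, whose perturbation series has positive terms. His result has been extended to the standard map \cite{BG}, and to trigonometric polynomials with suitably aligned phases \cite{ChM}. The series of the H\'enon map has no such termwise positivity.

In this paper we show that the limit $\Gamma=\lim_{q\to\infty}(24\pi^2/q^2)^qC_{1/q}$ exists for the map of \cite{MGN}, normalized as below. When $\Gamma\ne0$, it controls all resonances with small $p/q$, however large $p$ is:
\[
C_{p/q}=\frac{\Gamma}{(6\om^2)^q}\Bigl(\frac{20\pi^3\Gamma}{3\om^7}\Bigr)^{p-1}S_p\,\bigl(1+o(1)\bigr)^p\qquad(p/q\to0).
\]
Here $S_p>0$ is a Taylor coefficient for the semi-standard map with rotation number $q/p$. We deduce the number, the position and the size of the islands. We also obtain an analogue of Yoccoz's theorem on the optimality of the Brjuno condition. All these results apply to the H\'enon map.

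The proof has two parts. First, a return map is shown to be close to the semi-standard map. This follows the idea of parabolic renormalization \cite{Yoccoz,Shi}, and uses the complex-time technique developed for separatrix splitting by Lazutkin and Gelfreich \cite{GL,Gel}. Second, we prove that the positivity of the semi-standard series survives the perturbation, to all orders and for every rotation number.

\section{Resonant Coefficients near Elliptic Fixed Point}

We consider the symplectic map $(x_{n-1},x_n)\mapsto(x_n,x_{n+1})$ defined by
\begin{equation}
Lx_n+g(x_n)=0,\qquad Lx_n\equiv x_{n+1}-2\cos\om\,x_n+x_{n-1},\label{map}
\end{equation}
where $g(x)=x^2+g_3x^3+\cdots$ is real analytic near $0$ and independent of $\om$. Every map of \cite{MGN} with a non-zero quadratic term takes this form after a rescaling of $x$. The H\'enon map is the case $g=x^2$. We put
\[
\alpha=\om/2\pi,\qquad T=1/\alpha,\qquad\lambda=e^{i\om},
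\]
and write $f_k$ or $[f]_k$ for the $k$-th coefficient of a power series $f$.

The sequence $x_n=h(\lambda^nz)$, with $h=z+h_2z^2+\cdots$, solves Eq.(\ref{map}) formally if
\begin{equation}
D_kh_k=[g(h)]_k,\qquad D_k=2\cos\om-2\cos k\om .\label{rec}
\end{equation}
For irrational $\alpha$ this determines a formal invariant curve $h$. For $\alpha=p/q$ in lowest terms, $q\ge5$, it determines $h_2,\dots,h_{q-2}$, while $D_{q-1}=0$. The resonant coefficient is the obstruction
\begin{equation}
C_{p/q}=[g(h)]_{q-1}.\label{defC}
\end{equation}

Let us recall its meaning \cite{MGN,Meyer,SV}. Detune the frequency from $\om=2\pi p/q$ to $\om+\delta$. A normalizing transformation $x_n=A_n\lambda^n+\bar A_n\lambda^{-n}+O(|A_n|^2)$ gives the RG map, or resonant normal form,
\begin{equation}
A_{n+1}=A_ne^{i(\delta+\tau|A_n|^2+\cdots)}+ib\bar A_n^{q-1}+O(|\delta||A_n|^{q-1}+|A_n|^q),\label{RG}
\end{equation}
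with the twist
\[
\tau=-\frac1{2\sin\om}\Bigl(\frac2{1-\cos\om}+\frac1{\cos2\om-\cos\om}-3g_3\Bigr).
\]
To find $b$, put $\delta=0$ and treat $A,\bar A$ as independent. The orbit with $(A_0,\bar A_0)=(z,0)$ has $A_{\pm1}=z$ and $\bar A_{\pm1}=\mp ibz^{q-1}$ modulo $z^q$. Inserting it in Eq.(\ref{map}) gives $2b\sin\om=C_{p/q}$.

For small $\om$ we have $\tau<0$. If $C_{p/q}\ne0$, Meyer's theorem states that exactly two orbits of period $q$ bifurcate from the origin, one elliptic and one hyperbolic. They exist for small $\delta>0$ and form one chain of $q$ islands. With $A=\sqrt Je^{i\theta}$, they lie at $J\sim\delta/|\tau|$, $\sin q\theta=o(1)$. By Eq.(\ref{RG}) their traces are
\begin{equation}
2-\frac{q^3|\tau|}{\sin\om}\,C_{p/q}\,J^{q/2}\cos q\theta\,(1+o(1))\qquad(\delta\to0).\label{trace}
\end{equation}
The islands of the RG Hamiltonian have width $4\{|C_{p/q}|J^{q/2}/(q|\tau|\sin\om)\}^{1/2}$ in $J$, to leading order. So the sign of $C_{p/q}$ locates the islands, and its modulus gives their size.

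Two universal objects enter the answer. The semi-standard series $S=\sum S_kZ^k$ is defined by
\begin{equation}
S_1=1,\qquad(k-1)S_k=\sum_{j=1}^{k-1}\frac{j}{d_j^2}S_jS_{k-j},\qquad d_j=2|\sin\pi jT|.\label{S}
\end{equation}
For $T=q/p$, the numbers $S_1,\dots,S_p$ are defined and positive. The Brjuno function \cite{Yoccoz,MMY} is obtained by iterating
\begin{equation}
B(\alpha)=\log(1/\alpha)+\alpha B(\{1/\alpha\}),\qquad B(0)=0,\label{B}
\end{equation}
where $\{\cdot\}$ is the fractional part. It is a finite sum for rational $\alpha$. An irrational $\alpha$ is a Brjuno number if $B(\alpha)<\infty$.

\section{Renormalization Analysis of Resonances of Arbitrary Order}

We regard Eq.(\ref{map}) as a difference equation in a complex time $t$, and put $y=\im t$, $\zeta=e^{i\om t}$. We use
\begin{gather*}
\Delta f(t)=f(t+1)-f(t),\qquad\Delta^2f(t)=f(t+1)-2f(t)+f(t-1),\\
\langle f,\phi\rangle(t)=f(t)\phi(t+1)-f(t+1)\phi(t).
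\end{gather*}
The Wronskian satisfies
\begin{equation}
\langle f,\phi\rangle(t)-\langle f,\phi\rangle(t-1)=f\Delta^2\phi-\phi\Delta^2f.\label{wr}
\end{equation}
In the first two subsections, $M$ is an arbitrary fixed number and $\om\to0$. The constants $K$ and all error terms depend only on $g$ and $M$. We enlarge $M$ without comment, for example to apply Cauchy estimates.

\subsection{General Solution}

Let $I$ be a complex parameter, $E=I/(5T)$ and $\kappa=(1+10E)^{1/2}$. We start from an approximate solution with the renormalized frequency $\kappa\om$:
\begin{equation}
X^0(t,I)=\om^2\Bigl(-\frac{3\kappa^2}{2\cos^2(\kappa\om t/2)}+E(6+\cos\kappa\om t)\Bigr).\label{X0}
\end{equation}
It has period $T/\kappa$ and double poles at
\[
t_\pm(I)=\pm T/(2\kappa)=\pm(T-I)/2+O(\om|I|^2).
\]
For $I=0$ it reduces to $x^0=-6\om^2\zeta/(1+\zeta)^2$. Direct substitution gives
\[
X^0_{tt}+\om^2X^0+(X^0)^2=\om^4E^2(\cos\kappa\om t+6)(\cos\kappa\om t-4).
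\]
The operator $L-\partial_t^2-\om^2$ is $O(\om^4)$ on bounded analytic functions of $\om t$, and it multiplies $e^{\pm i\kappa\om t}$ by $O(\om^4E)$. Hence
\begin{equation}
r\equiv LX^0+g(X^0)=O(\om^6|\zeta|^2),\qquad X^0-x^0=O(\om^3|\zeta|)\label{res}
\end{equation}
for $|I|\le M|\zeta|^2$ and $t$ in the outer region
\[
\{|\re t|\le T/4,\ y\ge0\}\cup\{|\re t|\le T,\ y\ge1/(2\om)\}.
\]

We first construct an exact solution $X=X^0+\xi$ on $\Sigma=\{|\re t|<\min(2,y)\}$. Say that $f$ has exponent $\sigma$ if the norm $\sup_\Sigma|f|e^{\sigma y}$ is finite. We have $L=\nabla_{-\om}\nabla_\om$, where
\[
\nabla_af(t)=e^{-ia/2}f(t+\tfrac12)-e^{ia/2}f(t-\tfrac12).
\]
For $a<\sigma<a+2\pi$, the residue theorem shows that $\nabla_a$ has the right inverse
\begin{equation}
f\mapsto-\int\frac{e^{i(a+\pi)(t-t')}}{2\cos\pi(t-t')}f(t')\,dt'.\label{inv}
\end{equation}
The path goes straight from $0$ to $t$ and then vertically upwards. On this path $|\cos\pi(t-t')|\ge e^{\pi|\im(t-t')|}/K$. A change of $a$ by $2\pi$ only changes the sign of $\nabla_a$. So, for every $\sigma\notin a+2\pi\mathbb Z$, there is a right inverse of norm at most $K/\mathrm{dist}(\sigma,a+2\pi\mathbb Z)$. Composing two of them gives a right inverse $G_\sigma$ of $L$ of norm at most $K/\mathrm{dist}(\sigma,\mathcal Z)^2$, where $\mathcal Z=\pm\om+2\pi\mathbb Z$.

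Every closed interval of length $\om/2$ contains a point at distance at least $\om/4$ from $\mathcal Z$. Call such a point admissible. Given an admissible $\sigma_0$, choose admissible $\sigma_{l+1}\in[\sigma_l+\om/2,\sigma_l+\om]$ until the distance from $\mathcal Z$ exceeds a large fixed multiple of $\om$, and keep $\sigma_l$ constant afterwards. This takes a bounded number of steps. Multiplication by $2x^0$ raises the exponent by $\om$ and has norm $O(\om^2)$. Therefore
\[
\sum_{l\ge0}(-1)^lG_{\sigma_l}(2x^0)G_{\sigma_{l-1}}\cdots(2x^0)G_{\sigma_0}
\]
converges to a right inverse of $L+2x^0$ on functions of exponent $\sigma_0$. Its norm is $O(\om^{-2})$, and $\nabla_\om$ composed with it has norm $O(\om^{-1})$, uniformly in $\sigma_0$.

For $f=\sum_jf_j(t)I^j$ put $|f|_\nu=\sum_jM^j\sup_\Sigma|f_j||\zeta|^{2j-\nu}$, so that $|f\phi|_{\nu+\nu'}\le|f|_\nu|\phi|_{\nu'}$. Apply the above inverse to each $f_j$, with an admissible $\sigma_0\in[(\frac32-2j)\om,(2-2j)\om]$. This defines an operator $G$ with $|Gf|_{3/2}\le K\om^{-2}|f|_2$. By Eq.(\ref{res}), the right-hand side of
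\[
\xi=-G\bigl(r+g(X^0+\xi)-g(X^0)-2x^0\xi\bigr)
\]
is a contraction, with ratio $O(\om)$, of a ball $|\xi|_{3/2}\le K\om^4$. The fixed point gives a solution $X$, independent of $M$. The operators used commute with $f\mapsto\overline{f(-\bar t,\bar I)}$, so
\begin{equation}
X(-\bar t,\bar I)=\overline{X(t,I)}.\label{sym}
\end{equation}

Next we continue $X$ horizontally by means of Eq.(\ref{map}). In the outer region, $|\Delta^2\xi|\le K\om^2|\xi|+|r|$ and only $O(1/\om)$ steps are needed. Gronwall's inequality gives there, for $y\ge2$,
\begin{equation}
|\xi|+\om^{-1}|\Delta\xi|\le K\om^4|\zeta|^{3/2}.\label{outer}
\end{equation}

To approach the poles, let $|I|\le M$ and $t=t_\pm+s$, where $R_0\le\im s\le3/\om$, $\pm\re t\ge-1$ and $\pm\re s\le\im s$. There $X^0=-6s^{-2}+O(\om^2)$ and $r=O(s^{-6})$, so
\[
\Delta^2\xi-12s^{-2}\xi=O(\Phi),\qquad\Phi=|s|^{-6}+(\om^2+|s|^{-4}+|\xi|)|\xi|.
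\]
The functions $s^{-3}$ and $s^4$ satisfy $\Delta^2\phi=(12s^{-2}+O(s^{-4}))\phi$, and their Wronskian is $7+O(1/s)$. By Eq.(\ref{wr}), the increments of $\langle\xi,s^4\rangle$ and $\langle\xi,s^{-3}\rangle$ are $O(s^4\Phi)$ and $O(s^{-3}\Phi)$. By Eq.(\ref{outer}), their initial values near $\re t=0$ are $O(\om)$ and $O(\om^8)$.

Let $s_0,s_1,\dots$ be the successive points on a horizontal line, and put $e_l=|s_l|^4|\xi(t_\pm+s_l)|$. We recover $\xi$ from the two Wronskians. Since $|s_k|\le K|s_l|$ for $l<k$, this gives
\begin{equation}
e_k\le K+K|s_k|\sum_{l<k}|s_l|^4\Phi(s_l)\le K+K\sum_{l<k}\Bigl(\om+\frac{1+e_l}{|s_l|^3}\Bigr)e_l .\label{gron}
\end{equation}
Here $\sum\om\le K$ and $\sum|s_l|^{-3}\le KR_0^{-2}$. For a large fixed $R_0$, induction and Gronwall's inequality show that $X$ extends to this region, with
\begin{equation}
|\xi|\le K|s|^{-4}.\label{inner}
\end{equation}

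Any limit of $X(t_\pm+s,I)$ as $\om\to0$ therefore solves $\Delta^2x+g(x)=0$ and equals $-6s^{-2}+O(s^{-4})$. For each sign such a solution is unique. Indeed, for the difference of two of them, both Wronskians vanish at $\re s=\mp\infty$. The same estimate then gives $\sup e_l\le KR_0^{-2}\sup e_l$, so $e_l=0$. Thus $X(t_\pm+s,I)$ converges, locally uniformly in $s$ and uniformly in $|I|\le M$, to a limit independent of $I$.

\subsection{Return Map}

Put $\Psi(t,I)=(X(t,I),X(t+1,I))$. In these coordinates the map (\ref{map}) is $t\mapsto t+1$, and the Jacobian $\rho=\langle X_t,X_I\rangle$ is 1-periodic in $t$.

Near a point $t_0$ of the outer region, use the variables $(\om t,E/\zeta_0^2)$ and the values $(X/(\om^2\zeta_0),\Delta X/(\om^3\zeta_0))$, where $\zeta_0=e^{i\om t_0}$. Consider the box $|t-t_0|\le M$, $|I|\le M|\zeta_0|^2$. By Eqs.(\ref{X0}), (\ref{outer}) and Cauchy estimates, the derivative of $\Psi$ on it is, up to $O(\om)$, a bounded constant matrix of determinant $-6$. So $\Psi$ is invertible on such boxes. By periodicity, we have everywhere
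\begin{equation}
\rho=\rho_0(1+O(\om)),\qquad\rho_0=-3\om^7/(5\pi).\label{rho}
\end{equation}

Since $X^0$ has period $T/\kappa$, the two sides $\re t\approx\pm T/2$ describe the same points of phase space. We define the return map $F(t,I)=(t',I')$, from the right side to the left, by $\Psi(t',I')=\Psi(t,I)$. For $y\ge1/\om$ and $|I|\le M|\zeta|^2$, Eq.(\ref{outer}) gives
\begin{equation}
t'=t-T+I+O(\om|\zeta|^{1/2}),\qquad I'=I+O(\om|\zeta|^{5/2}).\label{Fout}
\end{equation}
By local uniqueness, $t'-t$ and $I'$ are holomorphic and 1-periodic in $t$. We shall continue $F$ down to the height
\[
y_1=\frac7{2\pi}\log\frac1\om .
\]

Fix $|I|\le M$, and let $U$ and $I_*$ be the mean values of $t'-t$ and $I'$ over a period. Near $y=2/\om$, these functions differ from their means by $O(e^{-2\pi/\om})$. Put
\begin{gather*}
Y_1(s)=X(t_++s,I),\qquad Y_2(s)=X(t_++s+U,I_*),\\
\phi=\frac{dY_2}{ds},\qquad a=\frac{Y_1-Y_2}{\phi},\qquad\Theta=\langle\phi,Y_1-Y_2\rangle .
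\end{gather*}
We study them for $|\re s|\le1$ and $R\le y\le2/\om$, where $R>2R_0$ is large and, for the moment, $y=\im s$. We have $I_*=I+O(\om)$ and $t_++U=t_-(I_*)+O(\om)$. At fixed $s$, the $I$-derivative of $X^0(t_\pm+s,I)$ is $O(\om^3)$. Hence Eq.(\ref{inner}) gives $Y_1-Y_2=O(y^{-4})$, $|\phi|\asymp y^{-3}$ and $a=O(1/y)$. Since $\phi$ solves the linearized equation, Eq.(\ref{wr}) yields
\begin{equation}
\Delta a=O(y^6\Theta),\qquad\Theta(s)-\Theta(s-1)=O\bigl(\phi\,(Y_1-Y_2)^2\bigr)=O(y^{-10}a).\label{sys}
\end{equation}

For a holomorphic $f$, let $m(y)$ be the maximum of $|f|$ on $|\re s|\le1$ at height $y$. Let $m_1(y)$ be that of $|\Delta f|$ on $-1\le\re s\le0$. Integrate $f(s')/(e^{2\pi i(s'-s)}-1)$ around the rectangle $|\re(s'-s)|\le\frac12$, $R\le\im s'\le2/\om$. For $R+1\le y\le2/\om-1$ we get
\[
m(y)\le K\Bigl(m(R)e^{-2\pi(y-R)}+m(2/\om)+m_1(y)+\int_R^{2/\om}m_1(y')\min(1,e^{-2\pi(y-y')})\,dy'\Bigr).
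\]
Apply this to $a$ and $\Theta$, which are $O(e^{-2/\om})$ near the top. Put $\beta(y)=e^{-2\pi y}+e^{-1/\om}y^{-8}$, $N_\Theta=\sup|\Theta|/\beta$ and $N_a=\sup|a|/(y^7\beta)$. Then Eq.(\ref{sys}) gives
\[
N_a\le K_R+KN_\Theta,\qquad N_\Theta\le K_R+KR^{-2}N_a,
\]
where only $K_R$ depends on $R$. For a large fixed $R$ we obtain
\begin{equation}
\Theta=O(\beta(y)),\qquad a=O(y^7\beta(y)).\label{exp}
\end{equation}

By Eqs.(\ref{sys}) and (\ref{exp}), the mean $\int_s^{s+1}\Theta(s')e^{-2\pi is'}ds'$ has derivative $O(y^{-3})$ for $y\le1/(7\om)$. For fixed $s$ it converges as $\om\to0$ to a limit independent of $I$, because $Y_1$ and $Y_2$ do. These limits therefore tend to a constant $\Theta_\infty$ as $y\to\infty$. It is a Stokes constant of the limiting equation, and depends only on $g$.

Around the height $y_1$, the function $\Theta e^{-2\pi is}$ is bounded. Any limit of its translates by $iy_1$ is bounded and periodic on the whole strip, hence constant. Thus
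\begin{equation}
\Theta(s)=(\Theta_\infty+o(1))e^{2\pi is}\qquad\text{for }y=y_1+O(1).\label{stokes}
\end{equation}

Now let $y_1-M\le y\le2/\om$, and let $I'$ range over a sufficiently large fixed disc. Both $Y_1(s)$ and $X(t_-(I')+s,I')$ equal $-\frac32\om^2/\sin^2(\om s/2)+O(y^{-4}+\om^3)$. By Rouch\'e's theorem, the equation $X(t_-(I')+s',I')=Y_1(s)$ has a unique solution
\[
s'=s+O(y^{-1}+\om^3y^3).
\]
It remains to solve $\Pi(I')=Y_1(s+1)$, where $\Pi(I')=X(t_-(I')+s'+1,I')$. Implicit differentiation and Taylor's formula give
\[
\frac{d\Pi}{dI'}=\frac{\rho}{X_t}=\frac{\rho_0}{\phi(s)}(1+o(1)),\qquad Y_1(s+1)-\Pi(I_*)=\frac{\Theta(s)+O(a^2)}{\phi(s)} .
\]
By Eq.(\ref{exp}), $\Theta=O(\om^7)$ and $a^2=o(\om^7)$. So there is a unique solution, $I'=I+\Theta(s)/\rho_0+o(1)$. It agrees with Eq.(\ref{Fout}) near $y=2/\om$, and therefore continues $F$.

Returning to $y=\im t$, we have for $y\ge y_1-M$ and $|I|\le M|\zeta|^2$
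\begin{equation}
I'=I+\frac{\Theta_\infty}{\rho_0}e^{2\pi i(t-T/2+I/2)}+o(1),\qquad t'=t-T+\frac{I+I'}2+o(1).\label{Fall}
\end{equation}
This follows from Eq.(\ref{stokes}) near $y_1$, and from Eq.(\ref{Fout}) for $y\ge1/\om$. In between, apply the maximum principle to the periodic error terms.

We introduce the coordinates
\begin{equation}
W=\om^{-7}\exp2\pi i\Bigl(\frac{t+t'}2+\frac{I-I'}4\Bigr),\qquad v=2\pi iI.\label{Wv}
\end{equation}
The bracket equals $t-T/2+I/2+o(1)$, so this is a valid change of variables on the cylinder $t\bmod1$. With $\mu=e^{-2\pi iT}$ and $\Lambda=10\pi^2i\Theta_\infty/3$, Eq.(\ref{Fall}) becomes
\begin{equation}
v'=v-\Lambda W+P(W,v),\qquad W'=\mu W\exp\bigl(v'+Q(W,v)\bigr).\label{F}
\end{equation}
Note that $|\zeta|^2\asymp|W|^{2\alpha}$. Thus, for any fixed $M_0>1$ and integer $n_0\ge2$, the functions $P,Q$ are holomorphic and bounded by some $\ve=o(1)$ on
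\[
0<|W|<M_0,\qquad|v|<M_0\min(1,|W|^{1/(2n_0)}).
\]
Let $P_{jm},Q_{jm}$ ($j\ge0$) be the coefficients of $v^jW^m$ in their Laurent series. We claim that
\begin{equation}
\begin{gathered}
|P_{jm}|,\,|Q_{jm}|\le\ve M_0^{-j-m},\qquad P_{jm}=Q_{jm}=0\quad(j+2n_0m<0),\\
Q_{00}=0,\qquad P_{j0}=0\quad(j<n_0).
\end{gathered}\label{PQ}
\end{equation}
The first line follows from Cauchy estimates, and $P_{00}=Q_{00}=0$ from Eq.(\ref{Fout}).

For the last assertion, note that $F$ preserves $\rho\,dt\wedge dI=\varrho(W,v)\,dW\wedge dv/W$. By Eq.(\ref{rho}), $\varrho$ has a Laurent series of the same kind, with $\varrho_{00}\ne0$. Monomials with $m<0$ have total degree $j+m\ge2n_0-1$. They may therefore be dropped from the invariance identity below degree $2n_0-2$. Setting $W=0$ in what remains, we find that $v\mapsto v+\sum_jP_{j0}v^j$ preserves $\sum_j\varrho_{j0}v^jdv$ to that degree. Integrating from $v=0$ shows that this map is the identity modulo $v^{2n_0-1}$. This proves Eq.(\ref{PQ}).

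\subsection{Persistence of Positivity}

Here we consider any map (\ref{F}) with $\Lambda=1$ which satisfies Eq.(\ref{PQ}). All constants are absolute, including $n_0$ and $M_0$, which will now be chosen. Let $p$ be the order of $\mu$, with $p=\infty$ for irrational $T$. Then $d_j=|\mu^j-1|\ne0$ for $0<j<p$.

Let $u(Z),v(Z)$ be series without constant terms, of degree less than $p$ if $p$ is finite, and put $W=Ze^u$. Suppose that $u$ has real coefficients and that, modulo $Z^p$,
\begin{equation}
v(\mu Z)-v(Z)=-W+P,\qquad u(\mu Z)-u(Z)=v(\mu Z)+Q.\label{curve}
\end{equation}
Here $P$ and $Q$ are evaluated at $(W,v)$. By Eq.(\ref{PQ}), $P/W$ and $Q$ are power series in $Z$.

As long as $W_1,\dots,W_k$ are positive, we measure a power series against $W$ itself:
\[
\|f\|_k=\max_{1\le l\le k}\frac1{W_l}\sum_{0\le j<l}|f_j|W_{l-j},\qquad\|f\|_0=0 .
\]
This seminorm is submultiplicative and invariant under $Z\mapsto\mu Z$. If $f_0=0$, it also satisfies $\|f\phi\|_k\le\|f\|_k\|\phi\|_{k-1}$. We argue by induction on $k\le p$, with the hypothesis
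\begin{equation}
0<\tfrac12W_j\le d_j^2u_j\le2W_j\quad(j<k),\qquad\|P/W\|_{k-1}\le1 .\label{H}
\end{equation}
It is empty for $k=1$. It implies $W_k>0$, and $|v_j|\le2W_j/d_j\le4d_ju_j$ for $j<k$.

\medskip\noindent{\it Bound for $W$.}
Differentiating $W=Ze^u$ gives
\begin{equation}
(l-1)W_l=\sum_{0<j<l}ju_jW_{l-j}.\label{dW}
\end{equation}
Use Eq.(\ref{H}) and symmetrize in $j\leftrightarrow l-j$. For $l\le k$ we find
\begin{equation}
\sum_{0<j<l}\frac{W_jW_{l-j}}{\max(d_j,d_{l-j})^2}\le4W_l .\label{key}
\end{equation}
Since $d_j\le2$, it follows that $\|W\|_k\le16$.

\medskip\noindent{\it Bound for each scale of $u$.}
For $d=2,1,\frac12,\dots$, let $u^{(d)}$ be the part of $u$ with $j<k$ and $d/2<d_j\le d$. Put $N=\max_d\|u^{(d)}\|_k$. Since $d_{i+j}\le d_i+d_j$, the coefficient $[(u^{(d)})^2]_l$ vanishes unless $d_l\le2d$. For $l<k$, Eqs.(\ref{H}) and (\ref{key}) give
\[
[(u^{(d)})^2]_l\le64W_l/d^2\le128(d_l/d)^2u_l .
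\]
Summing over the scales of $d_l$, we get $\|(u^{(d)})^2\|_k\le128\cdot\frac{16}3N\le700N$.

On the other hand, $W=\sum_iZe^{u-u^{(d)}}(u^{(d)})^i/i!$, and each term has non-negative coefficients up to order $k$. Weighting the $i$-th term by $i$ or by $i(i-1)$ produces $u^{(d)}W$ or $(u^{(d)})^2W$. The Cauchy--Schwarz inequality therefore gives
\[
[u^{(d)}W]_l^2\le W_l\,\bigl[\bigl((u^{(d)})^2+u^{(d)}\bigr)W\bigr]_l\qquad(l\le k).
\]
Thus $N^2\le701N$, that is, $N\le701$.

\medskip\noindent{\it Bound for $v$ and for negative powers of $W$.}
For an integer $\nu\ge1$, put $v^{[\nu]}=\nu^{-1}\sum_{0\le i<\nu}v(\mu^iZ)$. We have $|\mu^{\nu j}-1|\le\min(2,\nu d_j)$, and $|v^{[\nu]}_j|\le4\nu^{-1}\min(2,\nu d_j)u_j$ for $j<k$. Also $\sum_d\min(2,\nu d)\le K\log2\nu$. The bound on $N$ then gives, with an absolute constant $c_0$,
\begin{equation}
\|v^{[\nu]}\|_k\le K\nu^{-1/2},\qquad\Bigl\|\frac{W(\mu^\nu Z)}{W(Z)}\Bigr\|_k\le e^{\|u(\mu^\nu Z)-u(Z)\|_k}\le(2\nu)^{c_0}.\label{avg}
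\end{equation}
By Eq.(\ref{curve}), $v(Z)-v(\mu^iZ)=\sum_{l<i}(W-P)(\mu^lZ)$ modulo $Z^p$. With Eqs.(\ref{H}) and (\ref{avg}) this yields
\[
\|(v-v^{[\nu]})/W\|_{k-1}\le K\nu^{c_0+1}.
\]
Now $v^{[1]}=v$, and each coefficient of $v^{[\nu]}$ tends to zero as $\nu\to\infty$. Hence
\[
\frac{v^{n_0}}W=\sum_{\nu=1,2,4,\dots}\frac{v^{[\nu]}-v^{[2\nu]}}W\sum_{i=0}^{n_0-1}(v^{[\nu]})^i(v^{[2\nu]})^{n_0-1-i}.
\]
The inner sum has no constant term. So the $\nu$-th summand has $\|\cdot\|_k$ at most $n_0K^{n_0}\nu^{c_0+1-(n_0-1)/2}$. We fix $n_0>2c_0+3$, and conclude that
\begin{equation}
\|W\|_k,\quad\|v\|_k,\quad\|v^{n_0}/W\|_k\ \le\ K_1\label{three}
\end{equation}
for an absolute constant $K_1\geq 1$.

\medskip\noindent{\it End of the induction.}
Take $M_0=16K_1^2$. Write $Q=Q^0(v)+WQ^1$, where $Q^0$ collects the terms with $m=0$. By Eq.(\ref{PQ}), each monomial $v^jW^{m-1}$ of $P/W$ or $Q^1$ is a product of the three series in Eq.(\ref{three}). For $m\ge1$ its norm is at most $K_1^{j+m}$. For $m\le0$ its norm is at most $K_1^j$, and its coefficient is at most $\ve M_0^{-j/2}$. Summing, we get
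\[
\|P/W\|_k+\|Q^1\|_k\le K\ve .
\]
Further, $Q^0(v(\mu Z))-Q^0(v(Z))$ equals $-W+P$ times a divided difference of norm at most $K\ve$, modulo $Z^p$. Hence $|P_k|\le K\ve W_k$ and, if $k<p$, also $d_k|Q_k|\le K\ve W_k$. In the latter case Eq.(\ref{curve}) gives
\[
d_k^2u_k=W_k-P_k-(1-\mu^{-k})Q_k=(1+O(\ve))W_k .
\]
Since $u_k$ is real, Eq.(\ref{H}) holds for $k+1$, provided $\ve$ is below an absolute constant.

Comparing Eq.(\ref{dW}) with Eq.(\ref{S}) inductively, we finally obtain, for all finite $k\le p$,
\begin{equation}
W_k=S_k(1+O(\ve))^{k-1},\qquad[W-P]_k=S_k(1+O(\ve))^k .\label{pos}
\end{equation}

\subsection{Resonant Frequency : $2\pi p/q$}

Let $\alpha=p/q$ be small. We now relate $C_{p/q}$ to the return map. Until Eq.(\ref{link}), $\om$ is fixed, and error terms refer to $y\to\infty$ with $|\re t|\le3T/4$.

The function $x(t)=\sum_{k\le q-2}h_k(-6\om^2\zeta)^k$ has period $T$, and
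\begin{equation}
Lx+g(x)=C_{p/q}(-6\om^2\zeta)^{q-1}+O(\zeta^q).\label{defect}
\end{equation}
It differs from $X(t,0)$ by $O(|\zeta|^{3/2})$. So there is a unique curve $\gamma(t)=(t+\eta(t),I(t))$, with $\eta=O(|\zeta|^{1/2})$ and $I=O(|\zeta|^{5/2})$, such that $\Psi(\gamma(t))=(x(t),x(t+1))$. The periodicity of $x$ means that
\begin{equation}
F(\gamma(t))=\gamma(t-T)\qquad(\re t\approx T/2).\label{Fgamma}
\end{equation}

The points $\Psi(\gamma(t))$ and $\Psi(\gamma(t-1)+(1,0))$ differ only in the second component, by the defect (\ref{defect}). The corresponding column of $D\Psi^{-1}$ is $(-X_I,X_t)/\rho$. Up to factors $1+O(|\zeta|^{1/2})$, Eqs.(\ref{X0}) and (\ref{outer}) give
\[
X_t=-6i\om^3\zeta,\qquad X_I=\frac{\om^3}{20\pi\zeta},\qquad\rho=-2i\sin\om\,X_tX_I .
\]
Put $w=e^{2\pi it}$, so that $\zeta^q=w^p$. It follows that
\begin{gather*}
\eta(t)-\eta(t-1)=O(|\zeta|^{q-2}),\qquad I(t)-I(t-1)=cw^p\bigl(1+O(|\zeta|^{1/2})\bigr),\\
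c=\frac{10\pi i\,(-6\om^2)^{q-1}}{\om^3\sin\om}\,C_{p/q}.
\end{gather*}
Subtract $ctw^p$ from $I$, and remove the error terms with the right inverse (\ref{inv}) of $\nabla_0$. What remains is periodic and tends to zero. Therefore
\begin{equation}
\eta=\sum_{0<m<p}\eta_mw^m+O(|w|^{p-2\alpha}),\qquad I=\sum_{0<m\le p}I_mw^m+ctw^p+o(w^p).\label{expand}
\end{equation}
Since the $h_k$ are real, Eq.(\ref{sym}) and uniqueness give $\eta(-\bar t-1)=-\overline{\eta(t)}$ and $I(-\bar t-1)=\overline{I(t)}$. Thus $\eta_m$ is imaginary and $I_m$ is real for $m<p$.

Put $Z=\om^{-7}e^{2\pi i(t-T/2)}$. By Eq.(\ref{expand}), the coordinates (\ref{Wv}) of $\gamma(t)$ are $(Ze^u,v)$, where $u$ and $v$ are polynomials in $Z$ of degree less than $p$, up to errors $O(|Z|^{p-2\alpha})$ and $O(tZ^p)$ respectively. The same holds for $\gamma(t-T)$, with $\mu Z$ in place of $Z$. By Eq.(\ref{Fgamma}), these polynomials solve Eq.(\ref{curve}) modulo $Z^p$, with $-\Lambda W$ in place of $-W$. Moreover, Eqs.(\ref{Wv}) and (\ref{Fgamma}) show that
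\[
u_m=\om^{7m}\bigl(2\pi i\eta_m\cos\pi mT-\pi I_m\sin\pi mT\bigr),
\]
which is real.

We now compare the terms of order $Z^p$ in the $v$-component of Eq.(\ref{Fgamma}). The errors in $u$ and $v$ change $-\Lambda W+P$ only by $o(Z^p)$, by Eq.(\ref{PQ}). The term $I_pw^p$ cancels, since $\mu^p=1$. The secular term $ctw^p$ contributes $-2\pi icTw^p$ to $v'-v$, and $w^p=(-1)^q\om^{7p}Z^p$. We arrive at the exact identity
\begin{equation}
(6\om^2)^qC_{p/q}=\frac3{20\pi^3}\,\frac{\sin\om}\om\,\om^{7-7p}\,[\Lambda W-P]_p .\label{link}
\end{equation}

For $p=1$ the last factor is $\Lambda-P_{01}=\Lambda+o(1)$. Thus {\it the limit}
\begin{equation}
\Gamma=\lim_{q\to\infty}\Bigl(\frac{24\pi^2}{q^2}\Bigr)^qC_{1/q}=\frac{3\Lambda}{20\pi^3}=\frac{i\Theta_\infty}{2\pi}\label{Gamma}
\end{equation}
{\it exists for every $g$.} In particular, $\Lambda$ is real.

If $\Gamma\ne0$, we take $\Lambda W$ and $\Lambda Z$ as new variables. This keeps $u$ real. It also preserves Eq.(\ref{PQ}), because $M_0$ was arbitrary there. Then Eq.(\ref{pos}) gives $[\Lambda W-P]_p=\Lambda^pS_p(1+O(\ve))^p$. We have proved the main result.

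\medskip\noindent{\it Suppose $\Gamma\ne0$. There is $\alpha_0>0$, depending only on $g$, such that every reduced fraction $p/q\in(0,\alpha_0)$ satisfies
\begin{equation}
C_{p/q}=\frac{\Gamma}{(6\om^2)^q}\Bigl(\frac{20\pi^3\Gamma}{3\om^7}\Bigr)^{p-1}S_p\,(1+\ve_{p/q})^p .\label{main}
\end{equation}
Here $\ve_{p/q}$ is real, $|\ve_{p/q}|<\frac12$, and $\ve_{p/q}\to0$ as $p/q\to0$, uniformly in $p$. In particular, $C_{p/q}$ has the sign of $\Gamma^p$, and each of these resonances produces exactly one chain of $q$ islands.}

\subsection{Growth Rate and Non-resonant Frequency}

We need Davie's estimate of the semi-standard series for individual coefficients. Let $1=p_0\le p_1<\cdots$ be the denominators of the convergents of $T$. For $T=q/p$ the last one is $p$. Put $b_i=2\sum_{j<i}p_j^{-1}\log p_{j+1}$. We show that, with an absolute constant $K$,
\begin{equation}
\log S_k\le k(b_i+K)\quad(k\le p_i),\qquad\log S_{p_i}\ge p_i(b_i-K).\label{davie}
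\end{equation}

For irrational $T$, Davie's lemma (\cite{Davie}; see \cite[Lemma B.4]{CM}) provides a superadditive function $\mathcal K$ with $\mathcal K(0)=0$ such that
\[
-\log d_k\le\mathcal K(k)-\mathcal K(k-1),\qquad2\mathcal K(k)\le k(b_i+K)\quad(k<p_i).
\]
The solution of Eq.(\ref{S}) with all $d_j$ replaced by $1$ is $k^{k-1}/k!\le e^k$. Induction gives $S_k\le e^{2\mathcal K(k-1)}k^{k-1}/k!$, which proves the upper bound. It extends to rational $T$ by continuity.

For the lower bound, put $\ell(k)=\log(S_k/16)$ and $\ell(0)=0$. Eq.(\ref{key}) holds for $S$, so
\[
\ell(j+k)\ge\ell(j)+\ell(k)+2\log\frac2{\max(d_j,d_k)},
\]
and the last term is non-negative. Write $p_{i+1}=ap_i+p_{i-1}$, with $p_{-1}=0$, and use $d_{jp_i}\le2\pi j/p_{i+1}$. Splitting $a$ repeatedly into nearly equal halves, we obtain
\[
\ell(p_{i+1})\ge a\ell(p_i)+\ell(p_{i-1})+2(a-1)\log p_{i+1}-Ka .
\]
Here $a-1\ge p_{i+1}/p_i-2$. Hence $\max_{j\le i}(b_j-\ell(p_j)/p_j)$ grows by at most $6p_{i+1}^{-1}\log p_{i+1}+K/p_i$ when $i$ increases by one. These increments have a bounded sum, which proves Eq.(\ref{davie}).

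The $j$-th term of $B(\{T\})$ differs from $p_j^{-1}\log p_{j+1}$ by $O(p_j^{-1}\log2p_j)$ \cite{MMY}. So $p^{-1}\log S_p=2B(\{T\})+O(1)$. Combining this with Eqs.(\ref{B}) and (\ref{main}), we find that {\it if $\Gamma\ne0$, then uniformly for $\alpha=p/q\in(0,\alpha_0)$,}
\begin{equation}
\frac1q\log|C_{p/q}|=2B(p/q)-\log(24\pi^2)+O\Bigl(\alpha\log\frac1\alpha\Bigr).\label{brjuno}
\end{equation}

Finally, let $\alpha\in(0,\alpha_0)$ be irrational and $\Gamma\ne0$. After the rescaling by $\Lambda$, Eq.(\ref{curve}) has a unique formal solution $(u,v)$. Truncate $h$ at an arbitrarily high order and repeat the construction of $\gamma$. This shows that $u$ is real, so Eq.(\ref{pos}) applies. Since $W=Ze^u$ and $|v_j|\le8u_j$, the pair $(u,v)$ converges if and only if $S$ does. By Eq.(\ref{davie}), this happens if and only if $B(\alpha)<\infty$.

If $h$ converges, construct $\gamma$ from $x(t)=h(-6\om^2\zeta)$. The defect vanishes, so $\eta$ and $I$ are periodic and $(u,v)$ converges. Conversely, a convergent $(u,v)$ defines a curve $\gamma$ which satisfies Eq.(\ref{Fgamma}) and has periodic $\eta,I=O(w)$. Then $X(\gamma(t))$ is an exact solution of period $T$, asymptotic to $-6\om^2\zeta$. It is holomorphic in $\zeta$ near $0$, and its Taylor series is $h(-6\om^2\zeta)$.

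Therefore, {\it if $\Gamma\ne0$ and $\alpha\in(0,\alpha_0)$ is irrational, the invariant curve $h$ converges if and only if $\alpha$ is a Brjuno number.} The sufficiency is classical \cite{Poschel}; the new part is the necessity.

\section{Application to H\'enon Map}

We verify that $\Gamma>0$ for the H\'enon map, and more generally whenever all $g_m\ge0$. For the H\'enon map, $\Theta_\infty$ corresponds to the Stokes constant of Gelfreich and Sauzin \cite{GS}, who proved it to be non-zero by a positivity argument in the Borel plane. Eq.(\ref{Gamma}) allows an elementary version of that argument.

Let $\om=2\pi/q$. For $2\le k\le q-2$,
\[
0<D_k=D_{q-k}=4\sin\frac{(k-1)\om}2\sin\frac{(k+1)\om}2\le\om^2(k^2-1).
\]
By Eq.(\ref{rec}), the numbers $H_k=\om^{-2}(6\om^2)^kh_k$ are positive, $H_1=6$, and
\begin{equation}
\bigl(\min(k,q-k)^2-1\bigr)H_k\ge\sum_{0<j<k}H_jH_{k-j}.\label{Hk}
\end{equation}
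Induction gives $H_k\ge6k$. Put $m=\lfloor q/3\rfloor$ and $V_l=\sum_{l<i\le m}(i-l)H_{q-i}$. For $2\le l\le m$, Eq.(\ref{Hk}) implies
\[
\Delta^2V_l=H_{q-l}\ge\frac{12}{l^2-1}V_l .
\]
The sequence $\phi_l=1/\{l(l+1)(l+2)\}$ satisfies the opposite inequality, since $\Delta^2\phi_l=12\phi_l/\{(l-1)(l+3)\}$. By Eq.(\ref{wr}), $\langle V,\phi\rangle$ is non-decreasing in $l$, and it vanishes at $l=m$. So it is non-positive.

Hence $V_l/\phi_l$ is monotone, and the direction is fixed as follows. Eq.(\ref{wr}) with $f=\phi$ reads
\[
\langle\phi,V\rangle(l)-\langle\phi,V\rangle(l-1)=\phi_l\Delta^2V_l-V_l\Delta^2\phi_l\ge0 .
\]
The Wronskian in the preceding paragraph is to be taken in this order, that is, as $\phi_lV_{l+1}-\phi_{l+1}V_l\le0$. Thus $V_l/\phi_l$ is non-increasing, and
\[
V_1\ge l^3V_l/6\ge l^3q(m-l)^2/3 .
\]
By Eq.(\ref{defC}), $(6\om^2)^qC_{1/q}\ge72\om^6V_1$. Taking $l=\lfloor q/6\rfloor$ and letting $q\to\infty$, we obtain
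\[
\Gamma\ge(2\pi)^6/324>0 .
\]

Thus {\it for the H\'enon map, Eqs.(\ref{main}) and (\ref{brjuno}) hold with $C_{p/q}>0$ for every $p/q\in(0,\alpha_0)$. For irrational $\alpha\in(0,\alpha_0)$, the invariant curve $h$ converges exactly when $\alpha$ is a Brjuno number.}

The sign has a geometric meaning. By Eq.(\ref{trace}), the elliptic orbit has a point with $\theta=o(1)$. This orbit is unique, so it is invariant under the reversal $x_n\mapsto x_{-n}$. The reversal sends $\theta$ to $-\theta+o(1)$ and must fix that point. Hence every one of these chains is born with an island centred on the same half-line, $x_1=x_{-1}$, $x_0>0$. For these resonances and small detuning, this proves the numerically observed rule of the dominant symmetry line \cite{MacKay,DMS}.

\section{Conclusion}

The resonance structure near an elliptic fixed point has been determined for all resonances $p/q$ in an interval $(0,\alpha_0)$, under the single condition $\Gamma\ne0$. This condition holds for the H\'enon map and for every nonlinearity $g$ with non-negative coefficients. It yields the chains of islands expected in \cite{MGN} for all large $q$, together with those of every numerator $p$ in the interval. Eq.(\ref{main}) gives their position and size. At leading order the nonlinearity enters only through $\Gamma$, and the dependence on the arithmetic of $p/q$ is that of the semi-standard map. The same mechanism makes the Brjuno condition necessary for the complex invariant curve.

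We have not computed $\alpha_0$, and we make no claim for rotation numbers outside $(0,\alpha_0)$. The range of detuning in which a chain is described by the RG map (\ref{RG}) depends on $p/q$.

\end{document}
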